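\documentclass[a4paper,twoside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}

\title{On the factorization of iterates of $x^d+c$ in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $K$ be a number field, let $f(x)=x^d+c$ with $d\geq2$ and $c\in K^*$, and let $\alpha\in K$ be nonperiodic. We prove unconditionally that the number of irreducible factors of $f^n(x)-\alpha$ is bounded independently of $n$ whenever $1/c$ is not an algebraic integer, and also whenever $c$ is one. We obtain the same conclusion for every quadratic polynomial over $\Q$, which settles a conjecture of Jones and Levy on $x^2+1/a$. In large degree we show, with necessary exceptions, that $f^n(x)-\alpha$ has exactly as many factors as $f(x)-\alpha$. This is unconditional for fixed $c$. Under the $abc$-conjecture it holds uniformly in $c$ for a set of degrees of density one.
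\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a number field, let $f\in K[x]$ have degree at least two, and let $\alpha\in K$. The pair $(f,\alpha)$ is \emph{eventually stable} if the number of irreducible factors of $f^n(x)-\alpha$ in $K[x]$, counted with multiplicity, is bounded as $n$ grows. This property is a standard hypothesis in work on arboreal Galois representations, on prime divisors of orbits, and on integral points in backward orbits; see \cite{HJM,JL,Sookdeo}. Jones and Levy \cite[Conjecture 1.2]{JL} conjectured that it holds for every nonperiodic $\alpha$. Tucker and Zhu \cite{TZ} recently showed that it can fail for $x^d$ whenever $d$ is not a prime power, for instance for the pair $(x^6,-1)$.

Our subject is $f(x)=x^d+c$ with $c\neq0$. Here eventual stability is known when $\alpha=0$ and $c$ has positive valuation at some prime \cite{HJM}, and when $d$ is a power of $p$ and $c$ is integral at a prime above $p$ \cite[Theorem 1.3]{JL}. For composite degrees and arbitrary basepoints, Hindes \cite[Theorem 1.1]{Hindes} proved that $f^n(x)-\alpha$ has at most $\tau(d)$ factors. He assumes the $abc$-conjecture for $K$, that $\varphi(d)/d$ is close to $1$, that all prime factors of $d$ are large, that $f(\alpha)\neq\alpha$, and that $\min\{h(c),h(c-\alpha)\}>0$. Here and below, $\tau$ counts divisors, $\varphi$ is Euler's function, and $h$ is the absolute logarithmic Weil height.

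Our first theorem gives eventual stability without the $abc$-conjecture and in every degree.

\begin{thm}\label{thm:main}
Let $K$ be a number field, let $f(x)=x^d+c$ with $d\geq2$ and $c\in K^*$, and let $\alpha\in K$ be nonperiodic for $f$. Suppose that at least one of the following holds:
\begin{enumerate}
\item[\textup{(1)}] $1/c$ is not an algebraic integer;
\item[\textup{(2)}] for each prime $p\mid d$, the element $c$ is integral at some place of $K$ above $p$;
\item[\textup{(3)}] $d=2$ and $1+2/c$ is not a unit of $\mathcal{O}_K$.
\end{enumerate}
Then $(f,\alpha)$ is eventually stable.
\end{thm}

The hypothesis $c\neq0$ is necessary by \cite{TZ}. In the next two families nothing further is required.

\begin{cor}\label{cor:families}
Let $K$ be a number field and suppose that $f\in K[x]$ is either
\begin{enumerate}
\item[\textup{(1)}] $x^d+c$, where $d\geq2$ and $c$ is a nonzero algebraic integer, or
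\item[\textup{(2)}] a quadratic polynomial with coefficients in $\Q$ or in an imaginary quadratic field.
\end{enumerate}
Then for $\alpha\in K$, the pair $(f,\alpha)$ is eventually stable if and only if $\alpha$ is not periodic.
\end{cor}

\begin{rem}
In particular, $(x^2+1/a,0)$ is eventually stable over $\Q$ for all integers $a\neq0,-1$. This is \cite[Conjecture 1.4]{JL}. It was known for odd $a$ \cite{JL}, and for $|a|\leq10^9$ and several infinite families \cite{DHJMSS}. The new observation is that $x^2+1/a$ reduces to the Chebyshev polynomial $x^2-2$ modulo any prime dividing $2a+1$.
\end{rem}

The bound in Theorem \ref{thm:main} depends on $c$, $d$ and $\alpha$. In large degree we can find the exact number of factors. Consider the property
\begin{equation}\label{eq:star}
g\circ f^n\ \text{is irreducible over $K$ for all $n\geq1$ and all irreducible factors $g$ of $f-\alpha$.}\tag{$*$}
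\end{equation}
For a finite set $T$ of finite places of $K$, put $\|T\|=[K:\Q]^{-1}\sum_{v\in T}\log Nv$. For $t\in K\setminus\{0,1\}$, let $T(t)$ be the set of finite places at which $t$ or $1-t$ is not a unit. The $abc$-conjecture for $K$ says that there is a nonincreasing function $C_K:(0,1)\to[3,\infty)$ such that
\begin{equation}\label{eq:abc}
h(t)\leq(1+\epsilon)\|T(t)\|+C_K(\epsilon)\qquad\text{for all such $t$ and all $0<\epsilon<1$.}
\end{equation}

\begin{thm}\label{thm:large}
Let $K$ be a number field, let $\alpha\in K$, and let $f(x)=x^d+c$ with $c\in K$. Assume that $f(\alpha)\neq\alpha$ and $\min\{h(c),h(c-\alpha)\}>0$.
\begin{enumerate}
\item[\textup{(1)}] There is a constant $d_0(K,\alpha,c)$ such that \eqref{eq:star} holds for all $d\geq d_0(K,\alpha,c)$.
\item[\textup{(2)}] If the $abc$-conjecture holds for $K$, then there is a constant $\kappa\in(0,1)$, depending only on $K$ and $\alpha$, such that \eqref{eq:star} holds whenever $\kappa d>C_K(\kappa\varphi(d)/d)$.
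\end{enumerate}
In both cases, for every $n\geq1$ the polynomial $f^n(x)-\alpha$ has the same number of irreducible factors as $f(x)-\alpha$, and this number is at most $[K\cap\Q(\mu_d):\Q]\,\tau(d)$.
\end{thm}

\begin{rem}
For each $\delta>0$, part (2) applies to all large $d$ with $\varphi(d)\geq\delta d$, whatever their prime factors. Since $K\cap\Q(\mu_d)=\Q$ when $d$ is prime to the discriminant of $K$, it contains \cite[Theorem 1.1]{Hindes}. Part (1) is unconditional; compare \cite{DH2}, which treats $\alpha=0$ and irreducible $f$, uniformly for $S$-integral $c$, when $d$ has no small prime factors.
\end{rem}

\begin{rem}
Neither height condition can be dropped, even over $\Q$. For $(c,\alpha)=(2,3)$, the factor $g=x-1$ gives $g\circ f=x^d+1$, which is reducible unless $d$ is a power of $2$. For $(c,\alpha)=(0,16)$ and $d=2k$ with $k$ odd, the factor $g=x^k-4$ gives $g\circ f=x^{2k^2}-4$.
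\end{rem}

The degrees treated in \cite{Hindes} have positive lower density. We obtain density one, and all large degrees under a very mild growth condition on $C_K$. For comparison, the conjecture of \cite{RST} gives $C_\Q(\epsilon)=O(1/\epsilon)$.

\begin{cor}\label{cor:density}
Assume the $abc$-conjecture for $K$ and fix $\alpha\in K$. Let $\mathcal{G}_\alpha$ be the set of $d\geq2$ such that \eqref{eq:star} holds for every $c\in K$ with $c\neq\alpha-\alpha^d$ and $\min\{h(c),h(c-\alpha)\}>0$. Then $\mathcal{G}_\alpha$ has density one. If $\log\log C_K(\epsilon)=o(1/\epsilon)$ as $\epsilon\to0$, then $\mathcal{G}_\alpha$ contains all sufficiently large integers.
\end{cor}

Lastly, Theorem \ref{thm:main} proves new cases of a conjecture of Sookdeo \cite{Sookdeo}. Write $O_f^-(\alpha)=\bigcup_{n}f^{-n}(\alpha)$. For a finite set $S$ of places containing the archimedean ones, let $\mathcal{O}_{S,\gamma}$ be the set of $\beta\in\overline{K}$ that are not congruent to $\gamma$ modulo any prime of $K(\beta)$ lying over a place outside $S$.

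\begin{cor}\label{cor:integral}
Let $f$ be as in Theorem \ref{thm:main} or Corollary \ref{cor:families}. Then $O_f^-(\alpha)\cap\mathcal{O}_{S,\gamma}$ is finite for every $\alpha\in K$, every $S$, and every $\gamma\in K$ that is not preperiodic.
\end{cor}

\begin{rem}
We do not prove eventual stability for all $c\neq0$. Theorem \ref{thm:main} leaves out those $c$ for which $1/c$ is an algebraic integer lying in every prime above some $p\mid d$ (and, if $d=2$, for which $1+2/c$ is also a unit). Over $\Q$ these are the $c=1/a$ with $d\geq3$ and $\gcd(a,d)>1$; see \cite{LSS} for partial results when $\alpha=0$. For each such $c$ with $h(c-\alpha)>0$, Theorem \ref{thm:large}(1) leaves only finitely many $d$ undecided. The uniformity in $c$ in Theorem \ref{thm:large}(2) remains conditional.
\end{rem}

\section{Proofs}
In this section we prove Theorem \ref{thm:main} and its corollaries. The idea is to treat the prime factors $p$ of $d$ separately. For each $p$ we find a place at which the $p$-part of the local degree of the iterated preimages grows as fast as possible. The place may depend on $p$.

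Enlarging $K$ preserves conditions (1)--(3) and cannot decrease the number of factors. So until the end of the proof of Theorem \ref{thm:main} we assume that $\mu_d\subset K$, that $c\neq0$, and that $\alpha$ is not periodic. A \emph{branch} is a sequence $(\beta_n)_{n\geq0}$ in $\overline{K}$ with $\beta_0=\alpha$ and $f(\beta_{n+1})=\beta_n$. Its terms are distinct, and $K(\beta_{n+1})/K(\beta_n)$ is cyclic of degree dividing $d$. The canonical height satisfies $\hat{h}_f(\beta_n)=\hat{h}_f(\alpha)/d^n$, so $[K(\beta_n):K]\to\infty$ by Northcott's theorem.

For a finite place $v$, we normalize $v(K_v^*)=\Z$, write $\F$ for the residue field, and denote reduction by a bar. Let $p$ be a prime factor of $d$ and write $d=p^kd'$ with $p\nmid d'$. We say that a branch is \emph{$p$-full} if, for some finite place $v$ and some $K$-embedding $\overline{K}\to\overline{K}_v$,
\[
\ord_p[K_v(\beta_n):K_v]\geq kn-O(1)\qquad\text{as $n\to\infty$.}
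\]
The following is a variant of \cite[Proposition 2.1]{JL}.

\begin{lem}\label{lem:criterion}
If every branch is $p$-full for every prime $p\mid d$, then $(f,\alpha)$ is eventually stable.
\end{lem}
\begin{proof}
Since $K(\beta_{n+1})/K(\beta_n)$ is Galois, its degree is divisible by $[K_v(\beta_{n+1}):K_v(\beta_n)]$. Its degree also divides $d$. Hence, along a $p$-full branch, this degree is divisible by $p^k$ for all but finitely many $n$. It follows that along every branch it equals $d$ for all large $n$.

Call $\beta\in O_f^-(\alpha)$ \emph{stable} if $f^j-\beta$ is irreducible over $K(\beta)$ for all $j\geq1$. Preimages of stable points are stable, and we have just shown that every branch contains a stable point. By K\"onig's lemma there is an $n_0$ such that all points of $f^{-n_0}(\alpha)$ are stable. By Capelli's lemma, $g\circ f^j$ is then irreducible for all $j$ and all irreducible factors $g$ of $f^{n_0}-\alpha$.
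\end{proof}

The next lemma is the familiar Eisenstein-type argument; compare \cite{HJM} and \cite[Theorem 1.7]{JL}.

\begin{lem}\label{lem:eisenstein}
Suppose that $v(\alpha)<0\leq v(c)$, or that $v(\alpha)>0$ and $v(c)>0$. Then every branch is $p$-full for every $p\mid d$.
\end{lem}
\begin{proof}
In the second case all $v(\beta_n)$ are positive. If they were all at least $v(c)$, then we would have $v(\beta_n-\beta_{n+1})\geq v(\beta_{n+1}-\beta_{n+2})+v(c)$ for all $n$. This would force $\beta_0=\beta_1$. So in both cases $0\neq v(\beta_n)<v(c)$ for some $n$. Then $v(\beta_{n+j})=v(\beta_n)/d^j$ for all $j$, and the ramification indices give the claim.
\end{proof}

We now consider places above $p$. When $d=p^k$, the reduction of $f$ is a bijection, and this is what is used in \cite[Theorem 1.3]{JL}. (See \cite{AHPW} for the local Galois theory when $d=p$.) For other $d$, we must rule out branches that stay unramified while their residue fields grow. Such branches exist for $c=0$. We exclude them for $c\neq0$ by looking at the second Witt component, somewhat in the spirit of \cite{Buium}.

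\begin{prop}\label{prop:wild}
Let $p\mid d$, and suppose that $c$ and $\alpha$ are integral at a place $v\mid p$. Then every branch is $p$-full.
\end{prop}
\begin{proof}
Fix any embedding $\overline{K}\to\overline{K}_v$ and a uniformizer $\varpi$ of $K_v$. For $s\in\overline{\F}$, let $[s]\in K_v^{\mathrm{ur}}$ be its Teichm\"uller representative. Put
\[
\epsilon_n=\beta_n-[\bar\beta_n]\qquad\text{and}\qquad \eta(s)=c+[s-\bar{c}]-[s].
\]
Then $v(\epsilon_n)>0$ and $v(\eta(s))\geq1$. With $u=[\bar\beta_{n+1}]$ we have $u^d=[\bar\beta_n-\bar c]$, and therefore
\begin{equation}\label{eq:recursion}
\epsilon_n=\eta(\bar\beta_n)+(u+\epsilon_{n+1})^d-u^d.
\end{equation}

\noindent\textbf{Case (1):} Suppose that $v(\epsilon_n)<1$ for some $n$. Since $\varpi\mid p$, equation \eqref{eq:recursion} gives
\[
\epsilon_n\equiv\big(u^{p^k}+\epsilon_{n+1}^{p^k}\big)^{d'}-u^d\pmod{\varpi}.
\]
The right side is a unit times $\epsilon_{n+1}^{p^k}$ if $u\neq0$, and is $\epsilon_{n+1}^d$ if $u=0$. So $v(\epsilon_{n+1})$ equals $v(\epsilon_n)/p^k$ or $v(\epsilon_n)/d$, and we may repeat the argument. Thus the denominator of $v(\epsilon_{n+j})$ is divisible by $p^{kj-O(1)}$. As $\epsilon_{n+j}\in K_v^{\mathrm{ur}}(\beta_{n+j})$, so is the ramification index of $K_v(\beta_{n+j})/K_v$. Hence the branch is $p$-full.

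\medskip
\noindent\textbf{Case (2):} Suppose that $v(\epsilon_n)\geq1$ for all $n$. We derive a contradiction.

We first claim that there are an integer $\nu\geq1$ and a nonzero polynomial $Q\in\F[s]$, of degree $0$ or $p-1$, such that for all $s\in\overline{\F}$,
\begin{equation}\label{eq:Q}
v(\eta(s))\geq\nu\qquad\text{and}\qquad \big(\eta(s)/\varpi^\nu\big)^p\ \text{reduces to}\ Q(s).
\end{equation}
If $\bar c=0$, then $\eta(s)=c\neq0$, so we take $\nu=v(c)$ and $Q$ constant. Suppose that $\bar c\neq0$, and put $c_1=c-[\bar c]$. The addition law for Witt vectors gives
\[
\eta(s)\equiv c_1+p\big[W(\bar c,s-\bar c)^{1/p}\big]\pmod{p^2},\qquad W(a,b)=\frac{a^p+b^p-(a+b)^p}{p}\in\Z[a,b].
\]
The polynomial $W(\bar c,s-\bar c)$ has leading term $-\bar c\,s^{p-1}$. So \eqref{eq:Q} holds with $\nu=\min\{v(c_1),v(p)\}$. Here $Q$ is a nonzero constant if $v(c_1)<v(p)$, and has degree $p-1$ otherwise. This proves the claim.

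Because $p\mid d$, integral elements $x,y$ with $v(x-y)\geq1$ satisfy
\begin{equation}\label{eq:contract}
v(x^d-y^d)\geq v(x-y)+1.
\end{equation}
By \eqref{eq:recursion} and \eqref{eq:contract}, if all $v(\epsilon_n)\geq j\geq1$, then all $v(\epsilon_n)\geq\min\{\nu,j+1\}$. Hence all $v(\epsilon_n)\geq\nu$, and
\begin{equation}\label{eq:approx}
\epsilon_n\equiv\eta(\bar\beta_n)\pmod{\varpi^{\nu+1}}\qquad\text{for all $n$.}
\end{equation}

Suppose that the $\bar\beta_n$ take only finitely many values. Then they are all periodic for $\bar f$ and lie in one cycle, of length $r$ say, so $\bar\beta_{n+r}=\bar\beta_n$ for all $n$. Thus $v(\beta_{n+r}-\beta_n)=v(\epsilon_{n+r}-\epsilon_n)\geq1$, and applying \eqref{eq:contract} $n$ times gives $v(\beta_r-\beta_0)\geq n+1$. As $n$ is arbitrary, $\beta_r=\beta_0$, which is false.

Therefore $[\F(\bar\beta_n):\F]\to\infty$. Each degree $[\F(\bar\beta_{n+1}):\F(\bar\beta_n)]$ divides $d'$, since finite fields are perfect and $\mu_{d'}\subset\F$. So the prime-to-$p$ part of $[K_v(\beta_n):K_v]$ is unbounded, and some prime $\ell\neq p$ divides $[K_v(\beta_n):K_v(\beta_{n-1})]$ for infinitely many $n$. Fix $\zeta\in K$ of order $\ell$. For each such $n$, Kummer theory provides $\sigma\in\Gal(\overline{K}_v/K_v)$ with $\sigma\beta_n=\zeta\beta_n$. Since $\zeta=[\bar\zeta]$, we have $\sigma\epsilon_n=\zeta\epsilon_n$ and $\sigma\eta(\bar\beta_n)=\eta(\bar\zeta\bar\beta_n)$. Applying $\sigma$ to \eqref{eq:approx} and using \eqref{eq:Q}, we find that
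\[
Q(\bar\zeta s)=\bar\zeta^{\,p}\,Q(s)
\]
for $s=\bar\beta_n$. This holds for infinitely many $s$, hence identically. Comparing leading coefficients gives $\bar\zeta^{\,p}=1$ or $\bar\zeta^{\,p}=\bar\zeta^{\,p-1}$. Either way $\bar\zeta=1$, a contradiction.
\end{proof}

At places not above $p$ we use residue degrees instead. We need the elementary fact that, if $p$ is not the characteristic of $\F$, then
\begin{equation}\label{eq:cyclotomic}
\ord_p[\F(\mu_{p^j}):\F]\geq j-O(1)\qquad\text{as $j\to\infty$.}
\end{equation}
We also need a global input. This is the equidistribution theorem for points of small height \cite{BR,CL,FRL}, applied to the pullback by $\phi$ of the canonical adelic metric of $f$; see also \cite[Theorem 3.1]{Yuan}.

\begin{prop}\label{prop:equi}
Let $\phi\in K(x)$ be nonconstant and let $v$ be a finite place of $K$. There is a probability measure $\rho$ on the Berkovich projective line over $\C_v$ with the following property. For every sequence of distinct $\xi_n\in\overline{K}$ with $\hat{h}_f(\phi(\xi_n))\to0$, the uniform probability measures on the $\Gal(\overline{K}/K)$-orbits of the $\xi_n$ converge weakly to $\rho$.
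\end{prop}

\begin{prop}\label{prop:tame}
Let $p\mid d$, and suppose that $v(c)>0$ and $v(\alpha)=0$ at a place $v\nmid p$. Then every branch is $p$-full.
\end{prop}
\begin{proof}
For any embedding $\overline{K}\to\overline{K}_v$, the $\beta_n$ are units and $\bar\beta_{n+1}^{\,d}=\bar\beta_n$. If $p$ divides the multiplicative order of some $\bar\beta_n$, then $p^{kj}$ divides the order of $\bar\beta_{n+j}$, and the branch is $p$-full by \eqref{eq:cyclotomic}. We may therefore fix an embedding and suppose, for a contradiction, that every $K$-conjugate of every $\beta_n$ reduces to an element of order prime to $p$.

Since $[K(\beta_n):K]\to\infty$, there are a root of unity $\zeta\in\mu_d\setminus\{1\}$ and infinitely many $n$ for which some $\sigma_n\in\Gal(\overline{K}/K)$ satisfies $\sigma_n\beta_n=\zeta\beta_n$. For these $n$ put $\xi_n=\sigma_n(\beta_{n+1})/\beta_{n+1}$. Then $\xi_n^d=(\zeta\beta_n-c)/(\beta_n-c)$, so that
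\begin{equation}\label{eq:xi}
\xi_n^d-\zeta=\frac{(\zeta-1)c}{\beta_n-c}\qquad\text{and}\qquad\beta_n=\phi(\xi_n),\quad\text{where}\quad\phi(x)=c+\frac{(\zeta-1)c}{x^d-\zeta}.
\end{equation}
The function $\phi$ is nonconstant because $c\neq0$. Let $\omega\in K$ have order $p$. Then $\phi(\omega\xi_n)=\beta_n$ as well. So Proposition \ref{prop:equi} applies to both $(\xi_n)$ and $(\omega\xi_n)$, with the same limit $\rho$.

Let $A$ be the union of the closed Berkovich discs of radius $|c|_v^{1/d}<1$ centered at those roots $a$ of $x^d-\zeta$ for which $\bar a$ has order prime to $p$. By \eqref{eq:xi}, every conjugate $\xi$ of $\xi_n$ satisfies $|\xi^d-\zeta|_v\leq|c|_v$. So $\xi$ is within $|c|_v^{1/d}$ of some root of $x^d-\zeta$. Also $\xi$ is a quotient of two conjugates of $\beta_{n+1}$, so $\bar\xi$ has order prime to $p$. Hence all conjugates of $\xi_n$ lie in $A$, and all conjugates of $\omega\xi_n$ lie in $\omega A$. Both sets are compact, so $\rho(A)=\rho(\omega A)=1$. But they are disjoint, because $\omega A$ lies in residue classes of order divisible by $p$. This is a contradiction.
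\end{proof}

In degree two there is a second reduction for which the residue degrees can be computed.

\begin{prop}\label{prop:chebyshev}
Let $d=2$, and suppose that $v(c+2)>0$ and $v(\alpha)\geq0$ at a place $v\nmid2$. Then every branch is $2$-full.
\end{prop}
\begin{proof}
Write $\bar\beta_n=u_n+u_n^{-1}$ with $u_n\in\overline{\F}^*$. Since $\bar f=x^2-2$, we have $u_{n+1}^2=u_n^{\pm1}$. Choose $n$ with $[K(\beta_n):K(\beta_{n-1})]=2$. Then $-\beta_n$ is conjugate to $\beta_n$, so by changing the embedding we may replace $u_n$ by $-u_n$. One of $\pm u_n$ has even order, so we may assume that $u_n$ does. Then $2^j$ divides the order of $u_{n+j}$. As $[\F(u_{n+j}):\F(\bar\beta_{n+j})]\leq2$, the claim follows from \eqref{eq:cyclotomic}.
\end{proof}

These local results combine to give the first theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a prime $p\mid d$. By Lemma \ref{lem:criterion}, it suffices to show that every branch is $p$-full.

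Under (1), choose $v$ with $v(c)>0$. If $v(\alpha)\neq0$, apply Lemma \ref{lem:eisenstein}. If $v(\alpha)=0$, apply Proposition \ref{prop:wild} when $v\mid p$ and Proposition \ref{prop:tame} when $v\nmid p$.

Under (2), choose $v\mid p$ with $v(c)\geq0$. Apply Lemma \ref{lem:eisenstein} if $v(\alpha)<0$, and Proposition \ref{prop:wild} otherwise.

Under (3), we may assume that (1) fails. Then $1+2/c$ is a nonunit of $\mathcal{O}_K$, so $v(1+2/c)>0$ for some $v$. Thus $v(2)+v(1/c)=0$, which forces $v(2)=v(c)=0$ and $v(c+2)>0$. Apply Lemma \ref{lem:eisenstein} if $v(\alpha)<0$, and Proposition \ref{prop:chebyshev} otherwise.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:families}]
Periodic points are never eventually stable \cite[Section 1]{JL}, so let $\alpha$ be nonperiodic. The first family satisfies condition (2) of Theorem \ref{thm:main}. In the second family, an affine change of variable reduces us to $f=x^2+c$ with $c$ in $\Q$ or an imaginary quadratic field. The case $c=0$ is covered by \cite[Theorem 1.3]{JL}. If $c\neq0$ and conditions (1) and (3) both fail, then $b=1/c$ is a nonzero integer of that field and $1+2b$ is a root of unity. Since $|b|\geq1$, this forces $1+2b=-1$. Then $c=-1$, and condition (2) holds.
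\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:integral}]
If $(f,\alpha)$ is eventually stable, this is \cite[Theorems 2.5 and 2.6]{Sookdeo}; see also \cite[Theorem 3.1]{JL}. If $\alpha$ is periodic, we argue as in \cite[Section 3.1]{JL}. Up to a finite set, $O_f^-(\alpha)$ is the union of the backward orbits of the finitely many nonperiodic $\beta$ that $f$ maps into the cycle of $\alpha$. Each pair $(f,\beta)$ is eventually stable over $K(\beta)$, so the first case applies to it.
\end{proof}

\section{Large Degree}
We now prove Theorem \ref{thm:large}, and no longer assume that $\mu_d\subset K$. Put $D=[K:\Q]$, and let $h_0$ be the least positive height of an element of $K$. As in \cite{DH1,Hindes}, we turn a failure of \eqref{eq:star} into a perfect power. To allow small prime factors in $d$, we need to know more about the factors of a binomial, and we need a separate argument for exponents of Fermat--Catalan type $(2,2)$.

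\begin{lem}\label{lem:binomial}
Let $A\in K$ with $h(A)>0$, let $\beta^d=A$, and put $N=[K(\beta):K]$. There are a factorization $d=rm$ and a divisor $e$ of $d$ such that:
\begin{enumerate}
\item[\textup{(1)}] if $\theta=\beta^r$, then $x^r-\theta$ is irreducible over $K(\theta)$, and $m\ll_K h(A)$;
\item[\textup{(2)}] $\beta^e\in K$ and $N/e\geq\varphi(m)/(Dm)$.
\end{enumerate}
Moreover, $x^d-A$ has at most $[K\cap\Q(\mu_d):\Q]\,\tau(d)$ irreducible factors over $K$.
\end{lem}
\begin{proof}
Let $M=K(\mu_d)$ and $r=[M(\beta):M]$. By Kummer theory $r\mid d$, the element $\theta$ lies in $M$, and $x^r-\theta$ is irreducible over $M$. Since $\theta^m=A$, the binomial $x^m-A$ splits in $M$ and so has abelian Galois group over $K$. Schinzel's theorem \cite[Theorem 2]{Schinzel} then says that $A^w=b^m$ for some $b\in K$, where $w$ is the number of $m$th roots of unity in $K$. Hence $mh_0\leq wh(A)$, which proves (1).

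Let $e_0\mid m$ be the order of $\theta$ modulo $K^*$, and put $e=re_0$. The extension $K(\theta)/K$ is Galois, so it contains all the quotients $\sigma\theta/\theta$. These lie in $\mu_{e_0}$, and they generate $\mu_{e_0}$ by the minimality of $e_0$. So $[K(\theta):K]\geq\varphi(e_0)/D$, and
\[
\frac Ne=\frac{[K(\theta):K]}{e_0}\geq\frac{\varphi(e_0)}{De_0}\geq\frac{\varphi(m)}{Dm}.
\]

Finally, index the roots of $x^d-A$ by $\Z/d\Z$. The Galois group acts by maps $j\mapsto uj+b$, where $u$ is uniformly distributed over a subgroup of $(\Z/d\Z)^*$ of index $i=[K\cap\Q(\mu_d):\Q]$. Such a map has at most $\gcd(u-1,d)$ fixed points. By Burnside's lemma and Menon's identity, the number of orbits is at most
\[
\frac{i}{\varphi(d)}\sum_{u\in(\Z/d\Z)^*}\gcd(u-1,d)=i\,\tau(d).\qedhere
\]
\end{proof}

The next lemma collects two facts from \cite{DH1,Hindes} in the form that we need.

\begin{lem}\label{lem:power}
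Suppose that $h(c)>0$, that $d\geq2+(\log2)/h_0$, and that \eqref{eq:star} fails. Then there are a root $\beta$ of $f-\alpha$, a prime $p\mid d$, and $n\geq1$ with the following property. For each field $K\subseteq F\subseteq K(\beta)$, the minimal polynomial $g_F$ of $\beta$ over $F$ satisfies
\[
g_F(f^n(0))=\pm z^p\qquad\text{for some $z\in F$,}
\]
with the sign $+$ if $\deg g_F$ is even. Moreover, $h(f^j(0))\geq h(c)$ for all $j\geq1$.
\end{lem}
\begin{proof}
The last claim follows by induction from $h(f(x))\geq dh(x)-h(c)-\log2$.

Let $g$ be a factor violating \eqref{eq:star}, let $n\geq1$ be least with $g\circ f^n$ reducible, let $\gamma$ be a root of $g\circ f^{n-1}$, and put $\beta=f^{n-1}(\gamma)$. Then $[K(\gamma):K(\beta)]=d^{n-1}$, so $g_F\circ f^{n-1}$ is the minimal polynomial of $\gamma$ over $F$. By Capelli's lemma, $x^d-(\gamma-c)$ is reducible over $K(\gamma)$. By \cite[Chapter VI, Theorem 9.1]{Lang} we get $c-\gamma=\pm y^p$ for some prime $p\mid d$ and some $y\in K(\gamma)$; note that $-4y^4=-(2y^2)^2$. Now take norms to $F$. The norm of $c-\gamma$ is $g_F(f^{n-1}(c))=g_F(f^n(0))$.
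\end{proof}

For the unconditional statement we use two consequences of the theory of linear forms in logarithms. The first follows from the estimates of Matveev and Yu, as recorded in \cite[Section 3]{BEG}. The second is the Schinzel--Tijdeman theorem in the form \cite[Theorem 2.3]{BEG}.

\begin{prop}\label{prop:baker}
Let $F$ be a number field and let $S$ be a finite set of places of $F$ containing the archimedean ones.
\begin{enumerate}
\item[\textup{(1)}] There is a constant $C=C(F,S)$ such that $\log|\xi^p-1|_v\geq-C(1+h(\xi))\log p$ for all $v\in S$, all $p\geq3$, and all $\xi\in F^*$ with $\xi^p\neq1$.
\item[\textup{(2)}] Let $P\in\mathcal{O}_S[x]$ have degree at least $2$ and no multiple roots. If $P(z)=X^r$ with $z,X\in\mathcal{O}_S$ and $h(X)>0$, then $r$ is bounded in terms of $F$, $S$ and $P$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:large}]
The final assertion follows from \eqref{eq:star} and Lemma \ref{lem:binomial}, since $f^n-\alpha=\prod_g g\circ f^{n-1}$. So suppose that \eqref{eq:star} fails and that $d\geq2+(\log 2)/h_0$. Take $\beta,p,n$ from Lemma \ref{lem:power}, and take $N,r,m,e,\theta$ from Lemma \ref{lem:binomial} with $A=\alpha-c$. Put $X=f^n(0)$ and $H=h(X)$, so that $H\geq h(c)\geq h_0$.

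\medskip
\noindent\textbf{Part (1).} Here $c$ is fixed. Then $m$ is bounded and $\theta$ lies in a finite set, so we may regard $\theta$ and $F=K(\theta)$ as fixed. We must bound $r$. Let $S$ consist of the archimedean places of $F$ and those at which $c$ or $\theta$ is not integral. By Lemma \ref{lem:power},
\[
X^r-\theta=\pm z^p\qquad\text{with }X,z\in\mathcal{O}_S.
\]
If $z=0$, then $rh_0\leq h(\theta)$. So assume that $z\neq0$.

Suppose that $p>\max\{m,2\}$, so that $p\mid r$. Put $U=X^{r/p}$ and $\xi=\pm z/U$. Then $1-\xi^p=\theta/U^p$, and $h(\xi)\leq h(U)+O(1)$. As $U\in\mathcal{O}_S$, some $v\in S$ has $\log|U|_v\gg h(U)$. Since $h(U)\geq h_0$, Proposition \ref{prop:baker}(1) gives $p\,h(U)\ll h(U)\log p$. So $p$ is bounded in all cases. Proposition \ref{prop:baker}(2), applied to the finitely many polynomials $\theta\pm x^p$, now bounds $r$.

\medskip
\noindent\textbf{Part (2).} From now on, implied constants depend only on $K$ and $\alpha$. It suffices to prove that
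\begin{equation}\label{eq:goal}
d\ll C_K(\epsilon_0),\qquad\text{where }\epsilon_0=\frac{\varphi(d)}{20Dd}.
\end{equation}
By part (1) and Northcott's theorem, we may assume that $d$ and $h(c)$ exceed any given constant depending on $K$ and $\alpha$. Put $E=1+H/d$. Then $E/H$ is as small as we wish.

Let $g$ be the minimal polynomial of $\beta$ over $K$, so that $g(X)=\pm z^p$ with $z\in K$. Every root of $x^d-A$ has height $h(\beta)=h(A)/d\leq2H/d$. In particular $X$ is not such a root, and $h(z)\leq N(H+O(E))/p$. Also $g(0)^d=\pm A^N$, so $Nh(\beta)=h(g(0))\geq h_0$. Hence $NH\geq h_0d/2$, and \eqref{eq:goal} will follow once we show that
\begin{equation}\label{eq:goal2}
NH\leq10\,C_K(\epsilon_0).
\end{equation}

For $x\in K^*$, the set of finite places with $v(x)>0$ has size $\|\cdot\|$ at most $h(x)$, and the same is true for $v(x)<0$. Let $S$ be the set of finite places at which $g(0)$ is not a unit or $\alpha$ is not integral. Then $\|S\|\leq2Nh(\beta)+h(\alpha)=O(NE)$. Outside $S$, the element $A$ is a unit and $c$, $X$, $z$ are integral.

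\medskip
\noindent\textbf{Case (1):} Suppose that $N\geq2$ and $(N,p)\neq(2,2)$, so that $1/N+1/p\leq5/6$. Write $x^e-\beta^e=g(x)G(x)$ and put $t=X^e/\beta^e\in K$. Then $h(t)\geq eH-O(eE)$ and $1-t=\mp z^pG(X)/\beta^e$. Every place of $T(t)$ outside $S$ is a zero of $X$, $z$ or $G(X)$. Since $h(G(X))\leq(e-N)(H+O(E))$, we obtain
\[
\|T(t)\|\leq H+\frac{NH}{p}+(e-N)H+O(eE)\leq eH-\frac{NH}{6}+O(eE).
\]
Apply \eqref{eq:abc} with $\epsilon=N/(20e)$. By Lemma \ref{lem:binomial}(2) we have $\epsilon\geq\epsilon_0$, so
\[
\Big(\frac16-\frac1{20}\Big)NH\leq C_K(\epsilon_0)+O(eE).
\]
By Lemma \ref{lem:binomial} again, $e/N\leq Dm/\varphi(m)\ll\sqrt{m}$, where $m\leq d$ and $m\ll H$. Therefore
\[
\frac{eE}{NH}=\frac eN\Big(\frac1H+\frac1d\Big)\ll H^{-1/2}+d^{-1/2}.
\]
This is as small as we wish, and \eqref{eq:goal2} follows.

\medskip
\noindent\textbf{Case (2):} Suppose that $N=1$ or $N=p=2$. Write $X=Y+B$, where
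\[
(Y,B)=(c-\alpha,\ \alpha)\ \text{ if $n=1$},\qquad (Y,B)=(f^{n-1}(0)^d,\ c)\ \text{ if $n\geq2$.}
\]
If $n\geq2$, then $h(c)\leq h(f^{n-1}(0))=h(Y)/d\leq(2H+\log2)/d$. So for all $n$ we have $h(B)=O(E)$ and $h(Y)=H+O(E)$, and $Y$ is a unit outside a set of places of size $O(E)$.

We claim that $g(B)\neq0$. Otherwise $f(B)=\alpha$. For $B=\alpha$ this is excluded by hypothesis. For $B=c$ it gives $h(\alpha)\geq(d-1)h(c)-\log2$, which is false for large $d$. Note also that $h(g(B))=O(E)$.

We shall find $t\in K$ with
\begin{equation}\label{eq:t}
h(t)=H+O(E)\qquad\text{and}\qquad\|T(t)\|\leq H/2+O(E).
\end{equation}
Then \eqref{eq:abc} with $\epsilon=1/2$ gives $H/5\leq C_K(1/2)\leq C_K(\epsilon_0)$, which implies \eqref{eq:goal2}.

If $N=1$, then $Y+g(B)=g(X)=\pm z^p$. So $t=-Y/g(B)$ has $1-t=\pm z^p/g(B)$ and satisfies \eqref{eq:t}.

If $N=p=2$, then $g(X)=z^2$ by Lemma \ref{lem:power}. Write $g(x)=(x-s)^2-\Delta$, where $\Delta\neq0$ and $s,\Delta\in K$ have height $O(E)$. Put $u=X-s+z$. Then $\Delta/u=X-s-z$. So $u$ is a unit outside a set of size $O(E)$, and
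\[
u+\Delta/u=2(X-s).
\]
Since $h(y+1/y)=2h(y)+O(1)$ for $y=u/\sqrt{\Delta}$, we get $h(u)=H/2+O(E)$. Substituting $X=Y+B$ in the last display and completing the square gives
\[
(u-B+s)^2=g(B)+2uY.
\]
Put $t=(u-B+s)^2/g(B)$, so that $1-t=-2uY/g(B)$. Outside a set of size $O(E)$, every place of $T(t)$ is a zero of $u-B+s$. This element has height $H/2+O(E)$, so \eqref{eq:t} holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:density}]
For each $\delta>0$, Theorem \ref{thm:large}(2) shows that $\mathcal{G}_\alpha$ contains all large $d$ with $\varphi(d)\geq\delta d$. Since $\sum_{d\leq x}d/\varphi(d)\ll x$, the remaining $d$ have upper density $O(\delta)$. Letting $\delta\to0$ proves the first claim. For the second, recall that $\varphi(d)/d\gg1/\log\log d$. The growth condition then gives $C_K(\kappa\varphi(d)/d)\leq\exp\big((\log d)^{o(1)}\big)=o(d)$.
\end{proof}

\end{document}
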